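\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\theoremstyle{definition}
\newtheorem*{definition}{Definition}

\newcommand{\E}{\mathbb E}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Half}{\mathbb H}
\newcommand{\p}{\partial}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\rad}{\operatorname{rad}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\newenvironment{aside}
 {\par\medskip\hrule\medskip\noindent$\clubsuit$ \small\sffamily}
 {\par\medskip\hrule\medskip}

\begin{document}

\title[Existence of the Loewner trace]
{Existence of the Loewner trace for L\'evy and martingale driving functions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the Loewner chain driven by any L\'evy process is generated by
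a c\`adl\`ag curve. We also find the bounded ranges of diffusivity in which
every continuous martingale generates a curve.
\end{abstract}

\maketitle

\section{Introduction}

This paper settles the existence problem for Loewner traces driven by L\'evy
processes, which goes back to Guan and Winkel \cite[Conjecture 1]{GW}. It also
settles the corresponding problem for martingales of bounded diffusivity,
which comes from \cite{FS,MSY}. Let $W:[0,\infty)\to\R$ be c\`adl\`ag (right
continuous with left limits) with $W_0=0$. The solution of
\[
  \p_t g_t(z)=\frac{2}{g_t(z)-W_t},\qquad g_0(z)=z,
\]
maps a subdomain $H_t$ of the upper half plane $\Half$ conformally onto
$\Half$. The chain is \emph{generated by} $\gamma$ if, for each $t$, $H_t$ is
the unbounded component of $\Half\setminus\overline{\gamma[0,t]}$. Put
$f_t(w)=g_t^{-1}(w+W_t)$. We say that $W$ \emph{has a trace} if the limit
\begin{equation}\label{trace}
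  \gamma(t)=\lim_{y\downarrow0}f_t(iy)
\end{equation}
exists uniformly on bounded time intervals. In that case $\gamma$ is
c\`adl\`ag, is continuous if $W$ is, and generates the chain
(Lemma \ref{generate}).

\begin{theorem}\label{levy}
If $W$ is a real L\'evy process, then with probability one $W$ has a trace.
In particular, its Loewner chain is generated by a c\`adl\`ag curve.
\end{theorem}

Write $\sqrt\kappa\,B_t$ for the Brownian part of $W$. The case
$W=\sqrt\kappa\,B$ is $SLE_\kappa$, whose curve was constructed by Rohde and
Schramm \cite{RS} for $\kappa\ne8$ and by Lawler, Schramm and Werner
\cite{LSW} for $\kappa=8$. Drivers with jumps were proposed in \cite{ROKG} as
models of branching growth. Chen and Rohde \cite{CR} treated symmetric stable
processes, and a preprint of Guan \cite{Guan} considers their sums with
Brownian motion. The strongest earlier result is that of Peltola and
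Schreuder \cite{PS}. It covers $\kappa>8$, and it covers $\kappa<8$ provided
that $v^2\nu(dv)$ is upper Ahlfors regular near the origin, where $\nu$ is the
L\'evy measure. They suggest a way to remove this hypothesis when $\kappa<4$,
and they leave $\kappa=8$ open. The known proofs for $SLE_8$ use the uniform
spanning tree \cite{LSW} or the Gaussian free field \cite{AM}, and neither
tool is available once there are jumps.

Our proof makes no distinction between $8$ and any other number greater than
$4$, so it allows the diffusivity to be random and to pass through $8$. On a
filtered probability space satisfying the usual conditions, let
\begin{equation}\label{driver}
  W_t=M_t+\int_0^t\mu_s\,ds+J_t,\qquad d\langle M\rangle_t=\kappa_t\,dt .
\end{equation}
Here $M$ is a continuous local martingale with $M_0=0$, $\mu$ is progressively
measurable with locally square integrable paths, and $J$ is a L\'evy process
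for the filtration with no Brownian part.

\begin{theorem}\label{above4}
Suppose $4<\kappa_-\le\kappa_t\le\kappa_+<\infty$ for constants $\kappa_\pm$.
Then with probability one $W$ has a trace. If $W=M$, then also
$|\gamma(t)|\to\infty$ as $t\to\infty$, with probability one.
\end{theorem}

For $J=0$, Margarint, Shekhar and Yuan \cite[Theorem 1.2]{MSY} proved that the
limit \eqref{trace} exists, is continuous and generates the chain, provided
that $\kappa_t\in[\kappa_-,\kappa_+]$ with either $\kappa_+<8$ or
$8<\kappa_-\le\kappa_+<\infty$. Theorem \ref{above4} lowers their second
threshold from $8$ to $4$. This cannot be improved.

\begin{theorem}\label{sharp}
There is a continuous martingale with $\kappa_t\in\{4,8\}$ whose chain, with
probability one, is not generated by a continuous curve. Consequently, for
$0\le\kappa_-\le\kappa_+<\infty$ the following are equivalent.
\begin{itemize}
\item Every continuous martingale with $\kappa_t\in[\kappa_-,\kappa_+]$ drives
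a chain that is generated by a continuous curve with probability one.
\item Either $\kappa_->4$ or $\kappa_+<8$.
\end{itemize}
\end{theorem}

The example switches between $4$ and $8$ infinitely often in a bounded time
interval. A continuous diffusivity cannot do that.

\begin{theorem}\label{ito}
If $J=0$ in \eqref{driver} and $t\mapsto\kappa_t$ is continuous, then with
probability one the chain is generated by a continuous curve.
\end{theorem}

For instance, $|B_t|^\alpha$ generates a curve for all time when $\alpha>3/2$.
In \cite{MSY} this was shown up to the first time that the diffusivity
reaches $8$.

\subsection{Outline of the paper}

The plan has a parallel in Lawler's proof \cite{L} that two-sided radial $SLE$ is
continuous at its terminal point. He views the curve from an interior point
$z$ and follows the angle $\arg Z_t$, where $Z_t=g_t(z)-W_t$. A deterministic
lemma shows that backtracking of the curve makes $\sin\arg Z_t$ drop by a
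large factor. A Bessel estimate, valid whatever the past, shows that such a
drop is unlikely in a bounded amount of radial time. The resulting bounds are
then summed over scales.

His exponent $8/\kappa-1$ vanishes at $\kappa=8$, and we work with
another quantity. The angle is essentially $\log(Z_t/\overline{Z_t})$, and
radial time has rate $|1/Z_t-1/\overline{Z_t}|^2$. We replace
$\overline{Z_t}$ by the image $\tilde Z_t$ of a second point. The clock with
rate $|1/Z_t-1/\tilde Z_t|^2$ then measures the \emph{hyperbolic distance}
between the two points. In this clock $\log|Z_t/\tilde Z_t|$ drifts away from
zero when $\kappa_t>4$, up to errors controlled by the radial times. Hence two
points cannot become hyperbolically far apart while their images stay at
comparable distances from the driving function. This is
Proposition \ref{twopoint}, the main new estimate.

Section \ref{prelim} contains no probability. It reduces the existence of the
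trace to two conditions, which Section \ref{random} verifies for
$\kappa_->4$. There we test the forward flow on a lattice of starting points,
a device from \cite{MSY,Yuan}. As in \cite{PS}, jumps are absorbed into
supermartingale inequalities. Section \ref{proofs} proves the theorems. For
L\'evy processes with $\kappa\le4$ it uses the reverse flow of \cite{RS}.

\begin{aside}
The existence of the $SLE_8$ curve is not used anywhere. Taking
$W=\sqrt8\,B$ therefore gives a proof of that known theorem from the Loewner
equation and It\^o's formula alone.
\end{aside}

\subsection{Notation}

Let $T_z$ be the lifetime of the solution started at $z\in\Half$, so that
$H_t=\{z:T_z>t\}$. For $t<T_z$ we write
\[
  Z_t=X_t+iY_t=g_t(z)-W_t,\qquad A_t=a_t-ib_t=\frac1{Z_t},
\]
\[
  S_t=\sin\arg Z_t=Y_t|A_t|,\qquad \Upsilon_t=\frac{Y_t}{|g_t'(z)|}.
\]
We display the argument $z$ when needed, and a tilde marks the same quantities
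for a second point $\tilde z$. The hyperbolic distance $d_t$ on $H_t$ has
length element $|dz|/\Upsilon_t(z)$. Positive constants $c,C$ may change from
line to line.

\section{Preliminaries}\label{prelim}

In this section $W$ is a fixed c\`adl\`ag function.

\subsection{Chordal Loewner equation}

For background see \cite{LBook}, and see \cite{PS2} for drivers with jumps.
The map $g_t^{-1}(w)$ is jointly continuous in $(t,w)$, and
\begin{equation}\label{ode}
  \p_t\log Y_t=-2|A_t|^2,\qquad \p_t\log\Upsilon_t=-4b_t^2,\qquad
  \p_t\arg g_t'(z)=4a_tb_t .
\end{equation}
If $T_z<\infty$, then $Y_t\to0$ and $\liminf|Z_t|=0$ as $t\uparrow T_z$.
Koebe's theorems give
\begin{equation}\label{koebe}
  \tfrac12\Upsilon_t(z)\le\dist(z,\p H_t)\le2\Upsilon_t(z),\qquad
  |\log\Upsilon_t(z)-\log\Upsilon_t(\tilde z)|\le2d_t(z,\tilde z).
\end{equation}
It follows that if $\Upsilon_t(z)\ge e^{-n}$ and $|\zeta-z|\le e^{-n}/100$,
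then
\begin{equation}\label{near}
  \zeta\in H_t,\qquad d_t(z,\zeta)\le1/10,\qquad
  \Upsilon_t(\zeta)\ge e^{-n-1}.
\end{equation}

For $s<t$, the set $K_{s,t}=\{Z_s(z):s<T_z\le t\}$ is a hull of half-plane
capacity $2(t-s)$. Let
\[
  \rad(s,t)=\sup\{|w|:w\in K_{s,t}\},\qquad
  R(s,t)=\sqrt{t-s}+\sup_{s\le u<t}|W_u-W_s| .
\]
Note that $R(s,t)\to0$ both as $s\uparrow t$ and as $t\downarrow s$. The
standard bounds for hulls \cite[Section 3.4]{LBook} read
\begin{equation}\label{hull}
  \sqrt{t-s}\le\rad(s,t),\qquad |g_u(z)-g_s(z)|\le3\rad(s,t)
  \quad(s\le u\le t,\ z\in H_u).
\end{equation}
In particular $f_t(w)-w$ is bounded, uniformly on bounded time intervals.

\begin{lemma}\label{basic}
Suppose $s\le u<t$.
\begin{enumerate}
\item[(a)] If $u<T_z\le t$, then $|Z_u(z)|\le3R(s,t)$. Hence
$\rad(s,t)\le3R(s,t)$, and $Z_u(z)\to0$ as $u\uparrow T_z<\infty$.
\item[(b)] If $T_z>t$, then $|Z_u(z)|\le|Z_{t-}(z)|+3R(s,t)$.
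\item[(c)] $|W_{t-}-W_s|\le4\rad(s,t)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $h=\sqrt{t-s}$. Follow $z$ from time $u$ until $|Z|\le h$ for the first
time, or until time $t-$ if this does not happen. In case (a) it does happen.
During this period $g(z)$ moves by at most $2(t-s)/h=2h$, and $W$ moves by at
most $2\sup_{s\le v<t}|W_v-W_s|$. This gives (a) and (b). For (c), choose $z$
with $u<T_z\le t$. Then
\[
  |W_u-W_s|\le|Z_u(z)|+|g_u(z)-g_s(z)|+|Z_s(z)|\le3R(u,t)+4\rad(s,t),
\]
and we let $u\uparrow t$.
\end{proof}

The next lemma is the c\`adl\`ag version of \cite[Theorem 4.1]{RS}; see also
\cite{PS2}.

\begin{lemma}\label{generate}
If $W$ has a trace $\gamma$, then $\gamma$ is c\`adl\`ag, is continuous
wherever $W$ is, and generates the chain.
\end{lemma}

\begin{proof}
The first two assertions follow from uniform convergence, which also gives
$\gamma(t-)=\lim_{y\downarrow0}g_t^{-1}(W_{t-}+iy)$. Since
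$\gamma(s)\in\p H_s$, the open set $H_t$ misses $\overline{\gamma[0,t]}$. It
remains to show that $\Half\cap\p H_t\subset\overline{\gamma[0,t]}$.

Points $q$ that end a line segment $[z,q)\subset H_t$ are dense in
$\Half\cap\p H_t$. Take such a $q$ and let $\tau=T_q\le t$. For $s<\tau$ and
$\zeta\in[z,q)$, \eqref{hull} and Lemma \ref{basic}(c) give
\[
  |g_\tau(\zeta)-W_{\tau-}|\le|g_s(\zeta)-g_s(q)|+8\rad(s,\tau).
\]
Letting $\zeta\to q$ and then $s\uparrow\tau$, we find that $g_\tau^{-1}$
tends to $q$ along a path ending at $W_{\tau-}$. Lindel\"of's theorem, applied
to the bounded function $g_\tau^{-1}(w)-w$, shows that $q=\gamma(\tau-)$.
\end{proof}

\subsection{Deterministic lemmas}

\subsubsection{Two conditions}

Fix $T<\infty$ and consider the following conditions on $W$.

\begin{itemize}
\item[\textbf{(A)}] For each $r<\infty$ there is $C_r<\infty$ such that
$d_t(z,\tilde z)\le C_r\,n$ whenever $t\le T$, $n$ is a positive integer, and
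$z,\tilde z\in H_t$ satisfy
\[
  |z|,|\tilde z|\le r,\qquad \Upsilon_t,\tilde\Upsilon_t\ge e^{-n},\qquad
  1/2\le|Z_t/\tilde Z_t|\le2 .
\]
\item[\textbf{(B)}] If $z\in\Half$ has rational coordinates, $T_z\le T$ and
$\inf_{t<T_z}\Upsilon_t>0$, then
\[
  \int_0^{T_z}S_t|A_t|^2\,dt<\infty,\qquad \lim_{t\uparrow T_z}S_t=0 .
\]
\end{itemize}

\begin{aside}
Condition (A) forbids long thin channels, except possibly along the geodesic
from the tip to infinity. Condition (B) keeps the chain from spiraling around
a region that it is about to swallow. Our task is to show that together they
control the geodesic from the tip as well.
\end{aside}

\begin{lemma}\label{length}
Assume \textup{(A)}. Let $s\le T$, $m>0$, and let $I\subset\Half$ be a
vertical segment on which $m\le|w|\le2m$. Then the part of $f_s(I)$ where
$|z|\le r$ and $\Upsilon_s(z)<e^{-n}$ has Euclidean length at most
\[
  \epsilon_r(n):=C_r\sum_{k\ge n}(k+1)e^{-k}.
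\]
\end{lemma}

\begin{proof}
By (A), the part where $|z|\le r$ and $e^{-k-1}\le\Upsilon_s<e^{-k}$ has
hyperbolic diameter at most $C_r(k+1)$. It lies on a geodesic, so its
hyperbolic length obeys the same bound. Its Euclidean length is at most
$e^{-k}$ times its hyperbolic length.
\end{proof}

\begin{lemma}\label{jump}
Assume \textup{(A)}. If $\tau=0$, or if $\tau\le T$ is a jump time of $W$,
then $f_\tau(w)$ has a limit as $w\to0$ in $\Half$.
\end{lemma}

\begin{proof}
The map $f_0$ is the identity. Otherwise let $j=W_\tau-W_{\tau-}\ne0$,
$\tilde z=f_\tau(i|j|/4)$, and $z=f_\tau(w)$ with $|w|\le|j|/4$. Then
$Z_{\tau-}=w+j$, so $3/5\le|Z_{\tau-}/\tilde Z_{\tau-}|\le5/3$. Applying (A)
at times increasing to $\tau$, we get
\[
  \log\frac{|j|}{4\Im w}\le d_\tau(z,\tilde z)\le Cn
  \quad\text{whenever }\Upsilon_\tau,\tilde\Upsilon_\tau\ge e^{-n}.
\]
Therefore $\Im w\,|f_\tau'(w)|=\Upsilon_\tau(z)\le C(\Im w)^c$ for small
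$\Im w$. It follows that $f_\tau$ is H\"older continuous near $0$.
\end{proof}

\subsubsection{Exposed points}

\begin{definition}
A point $z\in H_s$ is \emph{exposed at time $s$} if either $S_u(z)=1$ for some
$u\in[s,T_z)$, or $\Upsilon_u(z)\to0$ as $u\uparrow T_z$.
\end{definition}

\begin{lemma}\label{buried}
Suppose that $s<T_z<\infty$ and
\[
  \sup_{s\le u<T_z}S_u\le\frac1{100},\qquad
  \int_s^{T_z}S_u|A_u|^2\,du\le\frac1{100}.
\]
If $\tilde z\in H_s$ and $|\tilde Z_s-Z_s|\le3Y_s$, then $\tilde z$ is not
exposed at time $s$.
\end{lemma}

\begin{proof}
Let $\psi_u=|\tilde Z_u-Z_u|/Y_u$, a continuous function of $u$. Either it is
identically zero, or
\[
  \p_u\log\psi=2\Re\bigl[A(\overline A-\tilde A)\bigr]
  \le2|A|^2|\tilde A|\,|\tilde Z-\overline Z|
  \le2(\psi+2)\,Y|A|^2|\tilde A| .
\]
As long as $\psi\le4$ we have $|\tilde Z|\ge|Z|-4Y\ge|Z|/2$, so the right side
is at most $24S|A|^2$. Since $3e^{0.24}<4$, the bounds $\psi<4$,
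$|\tilde Z|\ge|Z|/2$ and $\tilde Y\le5Y$ hold on
$[s,T_z\wedge T_{\tilde z})$. They force $T_{\tilde z}=T_z$, and they give
$\tilde S\le10S<1$ and $\tilde b\le20b$. Finally,
$\int_s^{T_z}b^2\,du=\int_s^{T_z}S^2|A|^2\,du<\infty$, so $\tilde\Upsilon$ is
bounded away from zero by \eqref{ode}.
\end{proof}

\begin{lemma}\label{exposed}
Assume \textup{(A)} and \textup{(B)}. For every $\epsilon>0$ there is $\rho>0$
with the following property. Suppose $z$ is exposed at time $s\le T$ and
$|Z_s|\le\rho$. Then $|f_s(w)-z|\le\epsilon$ for all $w\in\Half$ within
hyperbolic distance $1$ of the segment from $Z_s$ to $Z_s+20i|Z_s|$.
\end{lemma}

\begin{proof}
We take $\rho\le1$. Let $m=|Z_s|$ and $I=\{X_s+iy:Y_s\le y\le m\}$. The points
of $I$ have modulus in $[m,2m]$, and $f_s(I)$ lies in a disk
$\{|\cdot|\le r\}$ with $r$ independent of $s,z,\rho$. Each $w$ in the
statement is within hyperbolic distance $5$ of $I$. Choose $n$ with
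$\epsilon_r(n)+5e^{10-n}\le\epsilon$. By Lemma \ref{length} and \eqref{koebe},
it is enough to show that $\Upsilon_s<e^{-n}$ on $f_s(I)$ when $\rho$ is
small.

Let $\Lambda\subset\Half$ be a finite set of rational points that comes within
$e^{-n}/100$ of each point of $\Half\cap\{|\cdot|\le r\}$. Suppose
$\Upsilon_s\ge e^{-n}$ somewhere on $f_s(I)$. By \eqref{near} there is
$\zeta\in\Lambda$ with $Z_s(\zeta)$ within hyperbolic distance $1/10$ of $I$
and
\[
  \Upsilon_s(\zeta)\ge e^{-n-1},\qquad Y_s(\zeta)\le2\rho,\qquad
  |Z_s(z)-Z_s(\zeta)|\le3Y_s(\zeta).
\]
If $T_\zeta>T$, or if $\Upsilon_u(\zeta)\to0$ as $u\uparrow T_\zeta$, then
the first inequality and $s\le T$ confine $s$ to a compact subset of
$[0,T_\zeta)$. The second inequality then fails for small $\rho$. In the
remaining case (B) applies to $\zeta$. For small $\rho$ the second inequality
puts $s$ so close to $T_\zeta$ that $\zeta$ satisfies the hypotheses of
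Lemma \ref{buried}. The third then shows that $z$ is not exposed at time $s$,
a contradiction. Since $\Lambda$ is finite, one $\rho$ serves for all $\zeta$.
\end{proof}

\subsubsection{A criterion for the trace}

\begin{proposition}\label{criterion}
If \textup{(A)} and \textup{(B)} hold, then $f_t(iy)$ converges as
$y\downarrow0$, uniformly for $0\le t<T$.
\end{proposition}

\begin{proof}
Fix $\epsilon>0$ and take $\rho$ from Lemma \ref{exposed}.

\begin{itemize}
\item \textbf{Claim 1.} Suppose $s<t\le T$, $W$ is continuous at $t$, and
$R(s,t)\le\rho/4$. Then $\{f_t(iy):0<y\le\sqrt{t-s}\}$ has diameter at most
$4\epsilon$.
\end{itemize}

Choose a point of $K_{s,t}$ with modulus greater than $\rad(s,t)/2$, and pass
to the highest point of $K_{s,t}$ on the same vertical line. Let $\tilde z$ be
the image of that point under $f_s$. Then
\[
  s<T_{\tilde z}\le t,\qquad |\tilde Z_s|>\rad(s,t)/2,\qquad
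  \tilde z\in\overline{H_t}.
\]
We have $\tilde\Upsilon_u\to0$ as $u\uparrow T_{\tilde z}$. Indeed, otherwise
some disk about $\tilde z$ would lie in $H_u$ for all $u<T_{\tilde z}$, and
Harnack's inequality would give $Y_u\to0$ on that disk. This is impossible,
because the disk meets $H_t$, where $Y_u\ge Y_t>0$.

Let $z=f_t(iy)$ with $y\le\sqrt{t-s}$. We show that
$|z-\tilde z|\le2\epsilon$, which proves the claim because $\tilde z$ does not
depend on $y$. Since $S_t=1$, both $z$ and $\tilde z$ are exposed at each
$u\in[s,T_{\tilde z})$. At these times $|Z_u|,|\tilde Z_u|\le\rho$ by
Lemma \ref{basic}. Moreover, \eqref{hull} and Lemma \ref{basic}(c) give
\[
  |Z_s|\le|g_s(z)-g_t(z)|+y+|W_t-W_s|\le8\rad(s,t)\le16|\tilde Z_s| .
\]
As $u\uparrow T_{\tilde z}$ we have $\tilde Z_u\to0$, while $|Z_u|\ge y$.
Hence
\[
  \sigma:=\inf\{u\ge s:|\tilde Z_u|\le|Z_u|\}<T_{\tilde z}.
\]
Define the continuous functions
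\[
  D_u=|g_u(z)-g_u(\tilde z)|,\qquad
  \xi_u=g_u^{-1}\bigl(g_u(\tilde z)+iD_u\bigr)=f_u(\tilde Z_u+iD_u).
\]
If $\sigma=s$, then $D_s\le17|\tilde Z_s|$. If $\sigma>s$, then
$D_u\le2|\tilde Z_u|$ for $s\le u<\sigma$. We apply Lemma \ref{exposed} to
$\tilde z$, at time $s$ in the first case and at times $u\uparrow\sigma$ in
the second. Either way, $|\xi_\sigma-\tilde z|\le\epsilon$.

On the other hand, right continuity gives $D_\sigma\le2|Z_\sigma|$. The points
$Z_\sigma+iD_\sigma$ and $\tilde Z_\sigma+iD_\sigma$ are at Euclidean distance
$D_\sigma$ and have heights at least $D_\sigma$, so their hyperbolic distance
is at most $1$. Lemma \ref{exposed}, applied to $z$ at time $\sigma$, gives
$|\xi_\sigma-z|\le\epsilon$.

\begin{itemize}
\item \textbf{Claim 2.} There is $y_0>0$ such that
$\{f_t(iy):0<y\le y_0\}$ has diameter at most $4\epsilon$ for every $t<T$.
\end{itemize}

Since $f_t(iy)$ is right continuous in $t$, we may assume that $t>0$ and that
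$W$ is continuous at $t$. Let $\mathcal T$ be the finite set made up of $0$
and the times in $(0,T]$ at which $W$ has a jump of size at least $\rho/16$.
As $W$ is c\`adl\`ag, for small $y_0$ we have $R(t-y_0^2,t)\le\rho/4$ for all
$t\le T$ such that $[t-y_0^2,t]$ misses $\mathcal T$. Claim 1 covers these
$t$. Otherwise there is $\tau\in\mathcal T$ with $\tau<t\le\tau+y_0^2$, and
Lemma \ref{basic}(b) gives
\[
  |Z_\tau(f_t(iy))|\le y_0+3R(\tau,\tau+y_0^2),\qquad 0<y\le y_0 .
\]
The right side tends to zero with $y_0$. Lemma \ref{jump}, applied to the
finitely many maps $f_\tau$, now proves Claim 2. Since $\epsilon$ is
arbitrary, the proposition follows.
\end{proof}

\section{Random driving functions}\label{random}

\subsection{It\^o's formula and jumps}\label{reduce}

Let $W$ be as in \eqref{driver} and fix $T<\infty$. Remove the jumps of $J$ of
size greater than $n$, and set $\mu$ equal to zero once $\int\mu^2$ reaches
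$n$. With probability tending to one as $n\to\infty$, this does not change $W$
on $[0,T]$. We then move the mean of $J$ into $\mu$. Thus, for almost sure
statements on $[0,T]$, we may assume that $\int_0^T\mu_t^2\,dt$ is bounded by
a constant and that $J$ is a martingale whose L\'evy measure $\nu$ has bounded
support. Constants may depend on these data and on $T$.

Let $\omega(x)=\min\{x^2,x^{3/2}\}$. For each $\epsilon>0$ there is
$C_\epsilon<\infty$ such that
\begin{equation}\label{small}
  \int\omega(m|v|)\,\nu(dv)\le\epsilon m^2+C_\epsilon,\qquad m\ge0 .
\end{equation}
To see this, bound the integral by
$m^2\int_{|v|\le h}v^2\,d\nu+m^{3/2}\int_{|v|>h}|v|^{3/2}\,d\nu$ and take $h$
small. No regularity of $\nu$ is involved.

Suppose $\Phi$ is smooth on $\Half^2$, and let
$\phi(v)=\Phi(Z_t-v,\tilde Z_t-v)$ for real $v$. By It\^o's formula, the drift
of $\Phi(Z_t,\tilde Z_t)$ is the derivative of $\Phi$ along the vector field
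$(2A,2\tilde A)$ plus
\[
  \frac{\kappa_t}2\phi''(0)+\mu_t\phi'(0)
  +\int[\phi(v)-\phi(0)-v\phi'(0)]\,\nu(dv).
\]
By the \emph{main term} of the drift we mean what is left when the terms
containing $\mu$ and $\nu$ are omitted. All processes are considered before
the lifetimes of the points, and we localize by stopping when $Y$ or
$\tilde Y$ is small.

For the rest of this section we assume $4<\kappa_-\le\kappa_t\le\kappa_+$, and
we set
\[
  \beta=\frac{\kappa_--4}4,\qquad p=\frac\beta{\kappa_+}\in(0,1).
\]

\subsection{One point}

\begin{lemma}\label{B}
With probability one, \textup{(B)} holds.
\end{lemma}

\begin{proof}
Fix $z$. The function $\phi(v)=Y/|Z-v|$ has $\phi(0)=S$, $\phi'(0)=aS$ and
$\phi''(0)=(2a^2-b^2)S$. The derivative of $S$ along the flow is $-4a^2S$. So
the main term of the drift of $S$ is
\[
  S\bigl[(\kappa_t-4)a^2-\kappa_tb^2/2\bigr]\ge4\beta S|A|^2-Cb^2 .
\]
We also have $\phi(v)-\phi(0)-v\phi'(0)\ge-CS\,\omega(|Av|)$. This follows
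from Taylor's theorem if $|Av|\le1/2$, and from $\phi\ge0$ otherwise. Using
\eqref{small} and $|\mu a|\le\beta|A|^2+C\mu^2$, we find that
\[
  1-S_t+2\beta\int_0^tS_u|A_u|^2\,du-C\int_0^t(b_u^2+\mu_u^2+1)\,du
\]
is a local supermartingale.

Let $\sigma$ be the minimum of $T$, $T_z$ and the first time that
$\Upsilon\le e^{-n}$. By \eqref{ode}, the displayed process is bounded below
by a constant before time $\sigma$. Hence it converges as $t\uparrow\sigma$,
and $\E\int_0^\sigma S|A|^2\,du<\infty$. It follows that $S_t$ converges too.
If $\sigma=T_z$, then $\int_0^\sigma|A|^2\,du=\infty$, so the limit of $S_t$
is zero. Now let $n$ range over the positive integers and $z$ over the
rational points.
\end{proof}

\subsection{Two points}

\begin{proposition}\label{twopoint}
There is $C<\infty$ such that the following holds for all distinct
$z,\tilde z\in\Half$ and all $x\ge1$. With probability at least $1-e^{-x}$,
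\[
  d_t(z,\tilde z)\le d_0(z,\tilde z)+C\left[x+
  \left|\log\frac{|Z_t|}{|\tilde Z_t|}\right|
  +\log\frac{\Im z}{\Upsilon_t}
  +\log\frac{\Im\tilde z}{\tilde\Upsilon_t}\right]
\]
for all $t\le T$ with $t<T_z\wedge T_{\tilde z}$. If $W=M$, one can take
$T=\infty$.
\end{proposition}

\begin{proof}
Let $\Delta=|A-\tilde A|$ and
\[
  Q_t=\log\cosh^2\frac{d_t(z,\tilde z)}2
     =\log\frac{|\overline{Z_t}-\tilde Z_t|^2}{4Y_t\tilde Y_t}.
\]
Then $d_t-\log4\le Q_t\le d_t$. The driving function cancels in
$\overline Z-\tilde Z$, so $Q$ is absolutely continuous, and
\begin{equation}\label{clock}
  \p_tQ=-4\Re(\overline A\tilde A)+2|A|^2+2|\tilde A|^2=2\Delta^2 .
\end{equation}
For real $v$ put
\[
  V(v)=\log\frac{|Z-v|}{|\tilde Z-v|},\qquad F(v)=\log\cosh V(v),\qquad
  G(v)=e^{-pF(v)},
\]
and write $V,F,G$ for the values at $v=0$.

\begin{itemize}
\item \textbf{Claim 1.} The main term of the drift of $F$ is at least
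$\beta\Delta^2-C(b^2+\tilde b^2)$.
\end{itemize}

We have $V'(0)=\tilde a-a$ and $V''(0)=\Re(\tilde A^2-A^2)$, and the
derivative of $V$ along the flow is $-2\Re(\tilde A^2-A^2)$. The main term is
therefore
\[
  \Bigl(\frac{\kappa_t}2-2\Bigr)\tanh V\;\Re(\tilde A^2-A^2)
  +\frac{\kappa_t}2\,\frac{(a-\tilde a)^2}{\cosh^2V}.
\]
Now use the identities
\[
  \Re A^2=|A|^2-2b^2,\qquad (a-\tilde a)^2=\Delta^2-(b-\tilde b)^2,\qquad
  \tanh V=\frac{|\tilde A|^2-|A|^2}{|\tilde A|^2+|A|^2}.
\]
Up to an error of at most $C(b^2+\tilde b^2)$, the main term becomes
\[
  \Bigl(\frac{\kappa_t}2-2\Bigr)\bigl(|A|^2+|\tilde A|^2\bigr)\tanh^2V
  +\frac{\kappa_t}2\,\Delta^2\,(1-\tanh^2V).
\]
This is at least $\beta\Delta^2$, because $|A|^2+|\tilde A|^2\ge\Delta^2/2$.

\begin{itemize}
\item \textbf{Claim 2.} Let $m=\max\{|A|,|\tilde A|\}$ and $\delta=\Delta/m$.
For all real $v$,
\[
  G(v)-G-vG'(0)\le C\,G\,\delta^2\,\omega(m|v|).
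\]
\end{itemize}

By symmetry we may assume $|Z|\le|\tilde Z|$. Then $m=1/|Z|$ and
$\delta=|Z-\tilde Z|/|\tilde Z|\le2$.

If $m|v|\le1/2$, then $|Z-v|\ge|Z|/2$ and $|\tilde Z-v|\ge|\tilde Z|/2$, so
\[
  |V'(v)|\le4\Delta,\qquad |V''(v)|\le16m\Delta,\qquad
  |\tanh V(v)|\le4\delta .
\]
On this range we get $|F'(v)|\le4\Delta$, $|F''(v)|\le80\Delta^2$ and
$|F(v)-F|\le4$. Hence $|G''(v)|\le C\Delta^2G$, and Taylor's theorem gives the
claim.

Suppose now that $m|v|>1/2$, so that $1+m|v|\le C\omega(m|v|)$. Since
$|vG'(0)|\le4\delta^2m|v|\,G$, it suffices to prove
\begin{equation}\label{big}
  G(v)/G-1\le C\delta^2(1+m|v|).
\end{equation}
If $\delta\le1/2$, then $|Z|\ge|\tilde Z|/2$ and
\[
  \frac{G(v)}G\le\cosh V=1+\frac{(|Z|-|\tilde Z|)^2}{2|Z||\tilde Z|}
  \le1+\delta^2 .
\]
If $\delta>1/2$, we use $\cosh V\le|\tilde Z|/|Z|$ and
\[
  \cosh V(v)\ge\frac{\max\{|Z-v|,|\tilde Z-v|\}}{2|Z-v|}
  \ge\frac{|Z-\tilde Z|}{4(|Z|+|v|)}\ge\frac{|\tilde Z|}{8(|Z|+|v|)}
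\]
to get $G(v)/G\le8(1+m|v|)$. This proves \eqref{big} and Claim 2.

\medskip

We have $|F'(0)|\le\Delta$. By Claim 1 and the choice of $p$, the main term of
the drift of $G$ is at most
\[
  G\Bigl[-p\beta\Delta^2+\frac{p^2\kappa_+}2\Delta^2+C(b^2+\tilde b^2)\Bigr]
  =G\Bigl[-\frac{p\beta}2\Delta^2+C(b^2+\tilde b^2)\Bigr].
\]
By Claim 2 and \eqref{small}, the remaining terms add at most
$G\,[p\beta\Delta^2/4+C(\mu^2+1)]$. In view of \eqref{clock},
\[
  N_t=G_t\exp\left\{\frac{p\beta}8Q_t
      -C\int_0^t(b_u^2+\tilde b_u^2+\mu_u^2+1)\,du\right\}
\]
is a positive local supermartingale. So with probability at least $1-e^{-x}$
we have $N_t\le e^xN_0$ for all $t$. Take logarithms and use
\[
  G_0\le1,\qquad G_t\ge e^{-|V_t|},\qquad
  4\int_0^tb_u^2\,du=\log\frac{\Im z}{\Upsilon_t}
\]
to obtain the stated inequality. If $W=M$, the term $\mu^2+1$ is not needed
and no constant depends on $T$.
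\end{proof}

\begin{lemma}\label{A}
With probability one, \textup{(A)} holds. If $W=M$, it holds with $T=\infty$.
\end{lemma}

\begin{proof}
Fix a positive integer $r$. Let $\Lambda_n$ be the set of points $\zeta$ in
the square lattice of mesh $e^{-n}/100$ with $|\zeta|\le r+1$ and
$\Im\zeta\ge e^{-n-1}$. There are $O(e^{4n})$ pairs in $\Lambda_n$, and each
has $d_0=O(n)$. By the Borel--Cantelli lemma, there is a random $n_0$ such
that for $n\ge n_0$ the inequality of Proposition \ref{twopoint} holds with
$x=5n$ for all these pairs.

Let $z,\tilde z,t$ be as in (A), with $n\ge n_0$, and let $\zeta,\tilde\zeta$
be nearest lattice points to $z,\tilde z$. They satisfy \eqref{near} and
belong to $\Lambda_n$. Since $\log|Z_t(\cdot)|$ is $1$-Lipschitz for $d_t$, we
have $\bigl|\log|Z_t(\zeta)/Z_t(\tilde\zeta)|\bigr|\le1$. Hence
$d_t(z,\tilde z)\le d_t(\zeta,\tilde\zeta)+1/5\le Cn$. The case $n<n_0$
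follows from the case $n=n_0$ by enlarging the constant.
\end{proof}

\section{Proofs of main results}\label{proofs}

\subsection{Diffusivity greater than four}

\begin{proof}[Proof of Theorem \ref{above4}]
The existence of the trace follows from Lemmas \ref{B} and \ref{A} and
Proposition \ref{criterion}, applied for each integer $T$.

Now suppose $W=M$. We first show that for each $z$, with probability one,
\begin{equation}\label{dies}
  T_z<\infty\qquad\text{or}\qquad\Upsilon_t\to0 .
\end{equation}
The drift of $\log|Z_t|$ is
$(2-\kappa_t/2)(a^2-b^2)\le-2\beta|A|^2+Cb^2$, and its quadratic variation has
rate at most $\kappa_+|A|^2$. Let $\tau_t=\int_0^t|A_u|^2du$. Then
$|Z_t|^p\exp\{p\beta\tau_t-C\int_0^tb_u^2\,du\}$ is a positive local
supermartingale, so its paths are bounded. If $\Upsilon_t$ does not tend to
zero, it follows that $|Z_t|e^{\beta\tau_t}$ is bounded, and hence
$T_z=\int|Z_t|^2\,d\tau_t<\infty$. This proves \eqref{dies}.

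Fix $r$ and choose $n$ with $2\epsilon_{r+1}(n)+2e^{-n}<1$, using (A) with
$T=\infty$. Apply \eqref{dies} to a finite rational net. By \eqref{near},
there is a time $s$ such that $\Upsilon_u<e^{-n}$ on
$H_u\cap\{|\cdot|\le r+1\}$ for all $u\ge s$. By \eqref{hull}, for large $t$
there is $\tilde z$ with
\[
  s<T_{\tilde z}\le t,\qquad |\tilde z|>r+1,\qquad
  |\tilde Z_s|>\sup\{|Z_s(z)|:z\in H_s,\ |z|\le r\}.
\]
Suppose $z\in H_t$ and $|z|\le r$. Since $\tilde Z_u\to0$ as
$u\uparrow T_{\tilde z}$, there is $u\in(s,T_{\tilde z})$ at which $|Z_u|$ and
$|\tilde Z_u|$ have a common value $m$. Join $Z_u$ to $\tilde Z_u$ by going up
to height $m$, across, and down. The horizontal piece has hyperbolic length at
most $2$, and Lemma \ref{length} applies to the vertical pieces. So the image
of this path under $f_u$ has length less than $1$ inside
$\{|\cdot|\le r+1\}$. This is absurd, since the image joins $z$ to $\tilde z$.
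Thus $H_t$ misses $\{|\cdot|\le r\}$, and $|\gamma|\ge r$ after time $t$.
\end{proof}

\subsection{L\'evy processes}

By the L\'evy--It\^o decomposition, Theorem \ref{above4} contains the case
$\kappa>4$ of Theorem \ref{levy}. So let $0\le\kappa\le4$ and fix $T$. As in
Section \ref{reduce}, we may assume that $W_t=\sqrt\kappa\,B_t+\mu t+J_t$,
where $\mu$ is constant and $J$ is a martingale with bounded jumps. Let
$q=11/5$. The supermartingale in the next proof is of the type introduced in
\cite{RS}.

\begin{lemma}\label{moment}
There is $C<\infty$ such that for $t\le T$ and $w\in\Half$,
\[
  \E\,|f_t'(w)|^q\le C\,(|w|/\Im w)^{3/2}.
\]
\end{lemma}

\begin{proof}
With probability one $W$ is continuous at $t$. The reversed process
$\hat W_s=W_t-W_{(t-s)-}$ has the law of $W$ on $[0,t]$, where $W_{0-}=0$. The
process $h_s=g_{t-s}(f_t(w))-W_{(t-s)-}$ satisfies
\[
  dh_s=-\frac2{h_s}\,ds+d\hat W_s,\qquad h_0=w .
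\]
In this proof we write $1/h_s=a_s-ib_s$. Let
\[
  N_s=\left(\frac{|h_s|}{\Im h_s}\right)^{3/2}
      \exp\left\{2q\int_0^s(a_u^2-b_u^2)\,du\right\}.
\]
At $s=t$ the exponential equals $|f_t'(w)|^q$, so $|f_t'(w)|^q\le N_t$. The
main term of the drift of $N$ is $N$ times
\[
  \Bigl(2q-6+\frac{3\kappa}8\Bigr)a^2+\Bigl(\frac{3\kappa}4-2q\Bigr)b^2
  \le-\frac1{10|h|^2}.
\]
The other terms equal $N$ times
\[
  \tfrac32\mu a+\int\bigl[\,|1+v/h|^{3/2}-1-\tfrac32av\bigr]\,\nu(dv).
\]
The integrand is at most $C\omega(|v/h|)$, so by \eqref{small} this expression
is at most $1/(10|h|^2)+C$. Hence $e^{-Cs}N_s$ is a supermartingale, and the
lemma follows.
\end{proof}

To pass from fixed times to all times, we subdivide according to the
fluctuations of $W$, in the spirit of \cite{Guan}. Independence of increments
then takes the place of a modulus of continuity.

\begin{proof}[Proof of Theorem \ref{levy}]
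Fix $0<y\le1$ and $s\le T$. Let $\sigma_0=s$ and
\[
  \sigma_{k+1}=\inf\{u>\sigma_k:|W_u-W_{\sigma_k}|>y\},\qquad
  x_k=W_{\sigma_k}-W_s .
\]
Let $L$ be the number of $k\ge0$ with $\sigma_k\le s+y^2$, and let
$D=\sup_{0\le u\le y^2}|W_{s+u}-W_s|$. Doob's inequality gives
$\E\sup_{u\le h}W_u^2\le Ch$ for $h\le1$. Hence $\E D^2\le Cy^2$. For the same
reason, each of the independent gaps $\sigma_{k+1}-\sigma_k$ exceeds $cy^2$
with probability at least $1/2$, and so $\E L^4\le C$.

The Loewner equation and the distortion theorem give
$|\p_t\log(g_t^{-1})'(w)|\le C/y^2$ when $\Im w=y$. A second use of the
distortion theorem yields
\[
  \sup_{s\le t\le s+y^2}|f_t'(iy)|^q\le C\sum_{k<L}|f_s'(x_k+iy)|^q .
\]
The map $f_s$ is independent of $L$, $D$ and the $x_k$. By Lemma \ref{moment}
and H\"older's inequality, the expectation of the right side is at most
\[
  C\,\E\bigl[L(1+D/y)^{3/2}\bigr]
  \le C\,(\E L^4)^{1/4}\bigl(\E(1+D/y)^2\bigr)^{3/4}\le C .
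\]
Summing over $s=0,y^2,2y^2,\dots$ gives
\[
  \E\sup_{t\le T}\bigl(y|f_t'(iy)|\bigr)^q\le Cy^{q-2}=Cy^{1/5}.
\]
Therefore $\sum_n\sup_{t\le T}2^{-n}|f_t'(i2^{-n})|$ has finite expectation.
By distortion, with probability one
$\int_0^1\sup_{t\le T}|f_t'(iy)|\,dy<\infty$, and so the limit \eqref{trace}
exists uniformly on $[0,T]$.
\end{proof}

\subsection{A martingale without a curve}

We will make the hull spiral around a point. Deterministic spirals appear in
\cite{MR,LMR}; here the spiral has to be produced with no drift. The first
lemma explains why spiraling rules out a curve.

\begin{lemma}\label{winding}
Suppose the chain is generated by a continuous curve $\gamma$. If
$T_z<\infty$ and $\inf_{t<T_z}\Upsilon_t>0$, then the continuous branch of
$\arg g_t'(z)$ is bounded on $[0,T_z)$.
\end{lemma}

\begin{proof}
By \eqref{koebe}, $\gamma[0,T_z]$ avoids $z$. Also $\gamma(0)\in\R$. So the
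continuous branch of $\arg(\gamma(s)-z)$ that starts in $(-\pi,0)$ is bounded
in absolute value on $[0,T_z]$, say by $C_0\ge\pi$.

Fix $t<T_z$. The set $\Gamma=f_t(Z_t+i[0,\infty))$ is a simple path in $H_t$
from $z$ to infinity. Let $\theta(w)$ be the branch of $\arg(w-z)$ on
$\C\setminus\Gamma$ that takes values in $(-\pi,0)$ on $\R$. Then
$|\theta|\le C_0$ on $\R\cup\gamma[0,t]$, a set that contains $\p H_t$. On
$H_t\setminus\Gamma$, let $\theta^*(w)$ be the branch of
$\arg(g_t(w)-g_t(z))$ with values in $(-3\pi/2,\pi/2)$. The function
\[
  U(w)=\arg\frac{g_t(w)-g_t(z)}{w-z}=-2\int_0^t\Im[A_s(w)A_s(z)]\,ds
\]
is harmonic on $H_t$, vanishes at infinity, and equals $\arg g_t'(z)$ at $z$.
On the connected set $H_t\setminus\Gamma$ it differs from $\theta^*-\theta$ by
a constant multiple of $2\pi$. Taking $w$ near a large positive number shows
that the constant is zero. The maximum principle now gives
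$|U(z)|\le C_0+2\pi$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{sharp}]
Given Theorem \ref{above4} and the result of \cite{MSY} for $\kappa_+<8$, we
only need to construct the example. Let $W_t=\int_0^t\sqrt{\kappa_s}\,dB_s$.
For a point $z$ with $\Im z=1$, define $\eta$ by $\sinh\eta=X/Y$, and use the
clock $\tau=\int|A|^2\,dt$. Then $Y=e^{-2\tau}$, and It\^o's formula gives
\[
  d\eta=\Bigl(4-\frac\kappa2\Bigr)\tanh\eta\,d\tau+\sqrt\kappa\,dB^*_\tau
\]
for a standard Brownian motion $B^*$. By \eqref{ode},
\begin{equation}\label{three}
  \frac{dt}{d\tau}=e^{-4\tau}\cosh^2\eta,\qquad
  \frac{d\log\Upsilon}{d\tau}=-\frac4{\cosh^2\eta},\qquad
  \frac{d\arg g'(z)}{d\tau}=\frac{4\tanh\eta}{\cosh\eta}.
\end{equation}

Let $\ell_n=\log(n\log^2n)$ for $n\ge10$. Then
$3<\ell_n<\ell_{n+1}<\ell_n+1$ and
\[
  \sum_ne^{-\ell_n}<\infty,\qquad\sum_n\ell_ne^{-\ell_n}=\infty .
\]
Choose $z$ so that $\eta$ starts at $\ell_{10}$. Stage $n$ begins with
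$\eta=\ell_n$ and has two parts.
\begin{itemize}
\item Use $\kappa=4$ until $\eta$ leaves $(1,\ell_n+1)$. Call the stage
\emph{bad} if it leaves at $1$.
\item Then use $\kappa=8$ until $\eta=\ell_{n+1}$.
\end{itemize}
In the second part $\eta$ has no drift, so each stage ends in finite
$\tau$-time. The stages are independent. After time $T_z$ we set $\kappa_t=4$.

For the first part, $\chi(x)=\int_x^\infty dy/\cosh y$ is a scale function,
and $\chi(x)\asymp e^{-x}$ for $x\ge1$. So stage $n$ is bad with probability
$O(e^{-\ell_n})$, and only finitely many stages are bad. After the last of
them, $\eta\ge1$. The Green's function of the first part is
\[
  \mathcal G_n(x,y)=\frac{\cosh y}2\cdot
  \frac{[\chi(1)-\chi(x\wedge y)]\,[\chi(x\vee y)-\chi(\ell_n+1)]}
       {\chi(1)-\chi(\ell_n+1)} .
\]
It satisfies
\begin{equation}\label{green}
  \mathcal G_n(x,y)\le Ce^{y-(x\vee y)},\qquad
  \mathcal G_n(\ell_n,y)\ge ce^{y-\ell_n}\quad(2\le y\le\ell_n).
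\end{equation}
The three claims below hold with probability one. By Lemma \ref{winding}, they
prove the theorem.

\begin{itemize}
\item \textbf{Claim 1.} $T_z<\infty$.
\end{itemize}

The drift of $\eta$ is bounded, so each first part lasts at least a fixed
positive $\tau$-time with probability at least $1/2$. Hence, for large $n$,
stage $n$ begins after $\tau=cn$. During stage $n$ we have
$|\eta_\tau|\le\ell_n+1+2\sqrt8\sup_{u\le\tau}|B_u^*|$. Thus
$\eta_\tau=o(\tau)$, and the first equation in \eqref{three} gives the claim.

\begin{itemize}
\item \textbf{Claim 2.} $\inf_{t<T_z}\Upsilon_t>0$.
\end{itemize}

By \eqref{green}, the integral of $e^{-2\eta}\,d\tau$ over the first part of
stage $n$ has expectation $O(e^{-\ell_n})$. If the stage is not bad, its second
part is a Brownian motion started within distance $1$ above $\ell_{n+1}$ and
stopped at that level. The Green's function of this motion is bounded, so the
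integral over the second part has expectation $O(e^{-2\ell_n})$. Both bounds
are summable, and the second equation in \eqref{three} gives the claim.

\begin{itemize}
\item \textbf{Claim 3.} $\arg g_t'(z)\to\infty$ as $t\uparrow T_z$.
\end{itemize}

Let $I_n$ be the integral of $e^{-\eta}\,d\tau$ over the first part of stage
$n$. By \eqref{green}, $\E I_n\ge c\,\ell_ne^{-\ell_n}$, so
$\sum\E I_n=\infty$. Also
$\int\mathcal G_n(x,y)e^{-y}\,dy\le C(x+1)e^{-x}\le C$ for all $x$, and the
Markov property gives $\E I_n^2\le C\,\E I_n$. The $I_n$ are independent and
nonnegative, so Chebyshev's inequality shows that $\sum I_n=\infty$. Since
$\eta\ge1$ eventually, the third equation in \eqref{three} gives the claim.
\end{proof}

\subsection{Proof of Theorem \ref{ito}}

Let $\tau_0=0$. If $\kappa_{\tau_k}\le6$, let $\tau_{k+1}$ be the next time
that $\kappa_t=7$. Otherwise let it be the next time that $\kappa_t=5$. By
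continuity, a bounded interval contains only finitely many of these stopping
times.

On $[0,\tau_{k+1}-\tau_k]$, the driver $W_{\tau_k+\,\cdot}-W_{\tau_k}$ has
diffusivity either at most $7$, or at least $5$ and locally bounded. Stop it
at the end of this interval, or earlier if the diffusivity reaches a large
constant, and continue it as $\sqrt6$ times a Brownian motion. Then
\cite[Theorem 1.2]{MSY} or Theorem \ref{above4} applies. Letting the constant
tend to infinity, we see that the maps $f^k_t$ of the shifted driver have a
limit $\gamma^k(t)=\lim_{y\downarrow0}f_t^k(iy)$ that is continuous on this
interval, with $\gamma^k(0)=0$.

For a continuous driver, if the limit \eqref{trace} exists and is continuous
in $t$, then it generates the chain and each $f_t$ extends continuously to
$\overline\Half$ \cite[Theorem 4.1]{RS}. Suppose this is so up to time
$\tau_k$. Since $f_{\tau_k+t}=f_{\tau_k}\circ f_t^k$, the limit \eqref{trace}
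at time $\tau_k+t$ exists and equals $f_{\tau_k}(\gamma^k(t))$. It is
therefore continuous up to time $\tau_{k+1}$. Induction on $k$ completes the
proof. \qed

\end{document}
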